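\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{para}[thm]{}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\cO}{\mathcal{O}}
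\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\kb}{\mathfrak{b}}
\newcommand{\kP}{\mathfrak{P}}
\newcommand{\kC}{\mathfrak{C}}
\newcommand{\mm}{\mathrm{m}}
\newcommand{\ps}{\mathrm{ps}}

\begin{document}

\title[The residually reducible Fontaine--Mazur conjecture]{A short proof of the Fontaine--Mazur conjecture in the residually reducible case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Pan's theorem on the modularity of odd, regular, residually reducible two-dimensional Galois representations. The main point is that the irreducible locus of a pseudo-deformation space is connected in high dimension, however large the relevant class groups are. This replaces the theorem of Skinner--Wiles and its generalizations. A single argument then covers the ordinary and non-ordinary cases, all residual representations and all odd primes.
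\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the following case of a conjecture of Fontaine and Mazur \cite{FM}.

\begin{conj}[Fontaine--Mazur]\label{FMconj}
Let $\rho:G_\Q\to\GL_2(\overline{\Q}_p)$ be continuous, irreducible, odd, unramified almost everywhere and de Rham at $p$. Then a twist of $\rho$ is attached to a cuspidal eigenform.
\end{conj}

Suppose that $p$ is odd and that the Hodge--Tate weights are distinct. Kisin \cite{KisFM} and Emerton \cite{Eme} proved most cases in which the semisimplified reduction $\bar\rho$ stays irreducible over $\Q(\zeta_p)$. For $\bar\rho=\bar\chi_1\oplus\bar\chi_2$, Skinner and Wiles \cite{SW} treated ordinary $\rho$ when $\bar\chi_1/\bar\chi_2$ is non-trivial at $p$. Pan \cite{Pan} proved the remaining residually reducible cases, except for one local shape at $p=3$, which was settled by Zhang \cite{Zh}. We obtain all of these results from one statement.

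\begin{thm}\label{main}
Let $p$ be an odd prime and $F$ a totally real field in which $p$ splits completely. Let $\rho:G_F\to\GL_2(\overline{\Q}_p)$ be continuous and irreducible. Assume that
\begin{itemize}
\item $\rho$ is totally odd and unramified almost everywhere;
\item $\rho|_{G_{F_v}}$ is de Rham with distinct Hodge--Tate weights for every $v|p$;
\item $\bar\rho\cong\bar\rho_{\pi_0}$ for a regular algebraic cuspidal automorphic representation $\pi_0$ of $\GL_2(\A_F)$.
\end{itemize}
Then $\rho\cong\rho_\pi$ for a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_2(\A_F)$.
\end{thm}

\begin{cor}\label{maincor}
The last hypothesis can be omitted if $F/\Q$ is abelian, $\bar\rho=\bar\chi_1\oplus\bar\chi_2$, and $\bar\chi_1/\bar\chi_2$ extends to $G_\Q$. It can also be omitted if $F=\Q$. In particular, Conjecture \ref{FMconj} holds for odd $p$ and distinct Hodge--Tate weights.
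\end{cor}

The corollary contains Theorems 1.0.2, 1.0.4 and 7.1.1 of \cite{Pan}, without the restriction at $p=3$.

We keep the outer frame of \cite{SW} and \cite{Pan}. Completed homology gives a finite module $\mm$ over a pseudo-deformation ring $R$. There are three steps.
\begin{enumerate}
\item The components of the irreducible locus of $\Spec R/p$ are linked to each other by `nice' one-dimensional primes.
\item If a nice prime lies in $\Supp\mm$, then so does every component of $\Spec R$ through it.
\item An irreducible point of $\Supp\mm$ which is de Rham with distinct weights is classical.
\end{enumerate}

The first step has been the source of most of the complications. A pseudo-deformation ring comes with no useful bound on its number of relations. So one works with deformation rings of non-split extensions of $\bar\chi_2$ by $\bar\chi_1$, whose reducible loci grow with the class group of the field cut out by $\bar\chi_1/\bar\chi_2$. Skinner and Wiles control that class group by Washington's theorem, using a base change in which $p$ does not stay split. For this reason Pan first extends their ordinary theory, in two separate cases, and then joins $\rho$ to the ordinary locus, in three. Zhang's proof also passes through the ordinary locus. The recent treatment of $p=2$ in \cite{OAI} uses controlled towers of fields, marked local lines and a theorem of Thorne \cite{Th}. Dotto and Thorne \cite{DT} reach ordinary representations over general totally real fields by auxiliary Steinberg places, two rounds of patching and level lowering.

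Here step (1) is a piece of commutative algebra (Proposition \ref{conn}). We deform the \emph{split} representation $\bar\chi_1\oplus\bar\chi_2$. The diagonal torus grades the deformation ring, and the relations have weights $0$ and $\pm1$. So the irreducible locus of $\Spec R/p$ is the zero set of a section of a vector bundle whose rank is controlled by $H^2$. After making the coefficients of this section generic, we can apply Grothendieck's connectedness theorem. Only an Euler characteristic enters, and no class group has to be bounded. The device of generic coefficients is known from the generalized principal ideal theorem; see \cite{Bru}, and \cite{FU} for connectedness results of this type.

In step (2) we complete at the nice prime before patching, as is done for $p=2$ in \cite{OAI}, so that no denominators need to be tracked. The Taylor--Wiles primes come from a short Zariski density argument. In step (3) we include the places where $\rho$ is reducible, by studying a lattice over a curve through $\rho$. This is why no ordinary modularity lifting theorem is needed. The construction of $\mm$, its finiteness and the bound on its dimension are due to Pan (see also Pa\v{s}k\={u}nas \cite{Pas22}). We prove them again, following their ideas.

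\begin{rem}
No result of \cite{SW,Pan,Zh,Th,DT,OAI} is used, and neither is any other modularity lifting theorem. The exception is Serre's conjecture, which enters only in the residually irreducible case of Corollary \ref{maincor}. Beyond the classical theory of Hilbert modular forms, the deep inputs are local: the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$, recalled in \ref{local}, and the normality of local lifting rings \cite{BIP}. We do not reprove the ordinary theorems of \cite{SW,Pan} over fields in which $p$ is not split.
\end{rem}

Section \ref{sec2} carries out step (1). Section \ref{sec3} constructs $\mm$ and carries out step (3). Section \ref{sec4} contains step (2), and Section \ref{sec5} assembles the proof.

\subsection*{Notation}
The prime $p$ is odd. We fix a finite extension $E/\Q_p$ containing $\mu_p$, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. All our constructions commute with enlarging $E$, which we do freely. Irreducibility of Galois representations always means absolute irreducibility. The dimension of a prime $\kp\subset A$ is $\dim A/\kp$.

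For a finite place $v$ we write $k(v)$ for the residue field, $q_v$ for its order and $\Frob_v$ for a geometric Frobenius element. Class field theory sends uniformizers $\varpi_v$ to $\Frob_v$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$. The representation $\rho_\pi$ is normalized so that $\tr\rho_\pi(\Frob_v)$ is the eigenvalue of $T_v$. It is irreducible and de Rham, and it satisfies local-global compatibility at all finite places \cite{Ski}.

\section{The geometry of pseudo-deformation rings}\label{sec2}

\subsection{Setup and nice primes}

\begin{para}\label{setup}
Let $F$ be totally real of degree $d$. Let $S$ consist of the places above $p$ and a finite set $\Sigma$ of other finite places. Let $\bar\rho:G_{F,S}\to\GL_2(\F)$ be semisimple and totally odd, and let $\chi:G_{F,S}\to\cO^\times$ be a lift of $\det\bar\rho$ unramified outside $p$. For $v\in\Sigma$ we assume that $q_v\equiv1\bmod p$ and that $\bar\rho|_{G_{F_v}}$ is trivial. For such $v$ we fix an arithmetic Frobenius element $\phi_v$ and an element $\tau_v$ of inertia which generates its maximal pro-$p$ quotient. We also fix a complex conjugation $\sigma^*$.

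Let $t:G_{F,S}\to R^{\ps}$ be the universal pseudo-character lifting $\tr\bar\rho$ with determinant $\chi$. The ring $R^{\ps}$ is complete, local and Noetherian, and is topologically generated by the values of $t$ \cite{Che}. For $\zeta\in\mu_p$ put
\[R^\zeta=R^{\ps}/\bigl(t(\tau_v)-\zeta-\zeta^{-1}:v\in\Sigma\bigr).\]
The ring $\bar R=R^\zeta/\varpi$ does not depend on $\zeta$. Each prime $\kp$ gives a semisimple representation $\rho(\kp)$. It is defined over the residue field $k(\kp)$, because $\sigma^*$ has the distinct eigenvalues $\pm1$.
\end{para}

\begin{defn}
A one-dimensional prime $\kq$ of $\bar R$ is \emph{nice} if $t(\phi_v)-2\in\kq$ for all $v\in\Sigma$ and the Zariski closure of the image of $\rho(\kq)$ contains $\SL_2$.
\end{defn}

\begin{lem}\label{nice}
Every closed subset of $\Spec\bar R$ of dimension greater than $d+|\Sigma|$ contains a nice prime.
\end{lem}

\begin{proof}
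If $\kq$ is one-dimensional, then $\rho(\kq)$ has infinite image, since otherwise $\bar R/\kq$ would be generated by elements algebraic over $\F$. Its determinant has finite order, so the identity component of the Zariski closure is a non-trivial subgroup of $\SL_2$. If this subgroup is proper, then it is solvable and fixes exactly one or two lines. In that case $\rho(\kq)$ is reducible or induced from a quadratic extension.

Let $Y_F\subset\Spec\bar R$ be the reducible locus. For each of the finitely many quadratic extensions $L/F$ unramified outside $S$ and infinity, let $Y_L$ be the locus where $t$ vanishes off $G_L$. These sets are closed. We claim that $\dim Y_L\le d$, including for $L=F$.

Let $\Gamma_L$ be the maximal abelian pro-$p$ quotient of $G_{L,S}$ if $L=F$, and the $(-1)$-eigenspace of that quotient under $\mathrm{Gal}(L/F)$ otherwise. By class field theory $\Gamma_L$ has $\Z_p$-rank at most $d$. Choose $\gamma_1,\dots,\gamma_d\in G_L$ whose images generate an open subgroup. At a one-dimensional prime of $Y_L$ we have $t|_{G_L}=\theta+\bar\chi\theta^{-1}$, where a power of $\theta$ factors through $\Gamma_L$. If all the elements $t(\gamma_i)-\tr\bar\rho(\gamma_i)$ vanished there, then the $\theta(\gamma_i)$ would be roots of unity and the image would be finite. So these $d$ elements cut $Y_L$ down to at most the closed point, which proves the claim.

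Now impose the $|\Sigma|$ equations $t(\phi_v)=2$ on the given closed set. The result has dimension greater than $d$, so it contains a one-dimensional prime outside all the $Y_L$. This prime is nice.
\end{proof}

\subsection{Connectedness}

A closed subset $Z$ of the spectrum of a local ring is \emph{connected in dimension $n$} if, whenever its irreducible components are divided into two non-empty classes with unions $Z_1$ and $Z_2$, we have $\dim Z_1\cap Z_2\ge n$. Grothendieck's theorem says that the zero set of $e$ elements of the maximal ideal of a complete Noetherian local domain $A$ is connected in dimension $\dim A-e-1$ \cite[Theorem 2.4]{BR}.

\begin{prop}\label{conn}
There is a closed subset $Z\subset\Spec\bar R$ which is connected in dimension $2d-|\Sigma|-1$ and contains every prime $\kq$ with $\rho(\kq)$ irreducible.
\end{prop}

\begin{proof}
Put $h^i=\dim H^i(G_{F,S},\ad^0\bar\rho)$. The global Euler characteristic formula gives $h^1-h^2=h^0+2d$. If $\bar\rho$ is irreducible, then $\bar R$ is a quotient of a power series ring over $\F$ in $h^1$ variables by at most $h^2+|\Sigma|$ relations, and we take $Z=\Spec\bar R$. So let $\bar\rho=\diag(\bar\chi_1,\bar\chi_2)$ with $\bar\rho(\sigma^*)=\diag(1,-1)$. Then $h^1-h^2=2d+1$.

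\emph{Step 1: a graded presentation.} Let $\mathcal R$, with maximal ideal $\km$, be the complete local $\F$-algebra classifying lifts of $\bar\rho$ which have determinant $\bar\chi$ and send $\sigma^*$ to $\diag(1,-1)$. Write $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ for the universal lift. The tangent space of $\mathcal R$ is $H^1(G_{F,S},\ad^0\bar\rho)$, because each class has exactly one cocycle vanishing at $\sigma^*$.

The algebraic torus $\{\diag(*,1)\}$ acts by conjugation on each finite scheme $\Spec\mathcal R/\km^j$. This gives compatible $\Z$-gradings on the rings $\mathcal R/\km^j$, for which $a(g),b(g),c(g),d(g)$ have weights $0,1,-1,0$. Choose a basis of $\km/\km^2$ among the matrix entries of the universal lift minus $\bar\rho$. We get a presentation
\[\mathcal R=P/I,\qquad P=\F[[z_1,z_2,\dots,b_1,b_2,\dots,c_1,c_2,\dots]],\qquad I\subset\km_P^2,\]
with $h^1$ variables in all, where $z_j,b_j,c_j$ have weights $0,1,-1$. Variables of both weights $\pm1$ occur, since $H^1(G_{F,S},(\bar\chi_1/\bar\chi_2)^{\pm1})$ has dimension at least $d$. Let $P_w$ be the closed span of the monomials of weight $w$. The ideal $I$ is closed and is homogeneous modulo each $\km_P^j$, so it is stable under the projections to the $P_w$.

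For large $j$, the graded surjection $P/(\km_PI+\km_P^j)\to\mathcal R/\km^j$ has kernel $I/\km_PI$. Pairing with the obstruction to lifting along this surjection embeds the dual of $I/\km_PI$ in $H^2(G_{F,S},\ad^0\bar\rho)$. This is the argument of \cite[\S1.6]{Maz}; the condition at $\sigma^*$ can always be restored by conjugation, as $p$ is odd. To compute the obstruction, lift $a(g),b(g),c(g)$ to elements of weights $0,1,-1$, and solve for the last entry using the determinant. The resulting cocycle has entries of weights $0$ and $\pm1$. Hence no other weight occurs in $I/\km_PI$, and
\[I=(f_1,\dots,f_h),\qquad h\le h^2,\qquad f_i\in P_{w_i},\quad w_i\in\{-1,0,1\}.\]

\emph{Step 2: weight zero.} The ring $A=P_0$ is topologically generated by the $z_j$ and the products $b_jc_l$. It is a complete Noetherian local domain of dimension $h^1-1$. The $A$-module $P_1$ is generated by the $b_j$, and $P_{-1}$ by the $c_j$. Put
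\[I_0=I\cap A=\sum_i f_iP_{-w_i},\qquad \mathcal U=\Spec A\setminus V(b_jc_l:\text{all }j,l).\]
The trace of the universal lift defines a map $R^{\ps}/\varpi\to A/I_0$. It is surjective, because $a(g)$ and $d(g)$ are $\frac12(t(g)\pm t(\sigma^*g))$ and $b(g)c(g')=a(gg')-a(g)a(g')$. So $V(I_0)$ is a closed subset of $\Spec R^{\ps}/\varpi$.

Let $\kq$ be a one-dimensional prime of $R^{\ps}/\varpi$ with $\rho(\kq)$ irreducible. Write $\rho(\kq)$ in an eigenbasis of $\sigma^*$ over the local field $k(\kq)$. By the formulas above, its diagonal entries lift $\bar\chi_1$ and $\bar\chi_2$, and all products $b(g)c(g')$ have positive valuation. After a ramified quadratic extension and a diagonal conjugation, all $b(g)$ and $c(g)$ have positive valuation. Then $\rho(\kq)$ is a lift of $\bar\rho$, so $\kq\in V(I_0)$. Such primes are dense in the irreducible locus, which therefore lies in $V(I_0)$. It lies in $\mathcal U$ as well, since all products $b(g)c(g')$ vanish outside $\mathcal U$.

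\emph{Step 3: generic coefficients.} Let $(e_{ij})_j$ be the list $(b_j)$, $(1)$ or $(c_j)$, according as $w_i$ is $1$, $0$ or $-1$. A monomial of weight $w_i$ and degree at least two is some $e_{ij}$ times a non-constant monomial of weight zero. Therefore
\[f_i=\sum_j\alpha_{ij}e_{ij}\qquad\text{with }\alpha_{ij}\in\km_A.\]
Introduce indeterminates $u=(u_{ij})$, say $n$ of them. Let $J\subset A[u]$ be the ideal generated by the sets $(\sum_ju_{ij}e_{ij})P_{-w_i}$. Where $b_jc_l$ is invertible, the $i$-th set amounts to a single equation, which expresses one of the variables $u_{i\bullet}$ linearly in terms of the others. So over $\mathcal U$ the scheme $V(J)$ is a vector bundle of rank $n-h$. Its closure is defined by a prime ideal $\kP\supset J$ which is homogeneous in $u$ and satisfies $\kP\cap A=0$.

Let $A'$ be the completion of $A[u]/\kP$ at $(\km_A,u)$. It is the product of the graded pieces of $A[u]/\kP$, so it is a domain, as one sees from terms of lowest degree. By the dimension formula,
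\[\dim A'=\dim A+n-h\ge 2d+n.\]
The $n$ elements $u_{ij}-\alpha_{ij}$ lie in the maximal ideal of $A'$. Their zero set is the closed subset of $\Spec A$ defined by $\kP|_{u=\alpha}$. Since $J|_{u=\alpha}=I_0$, this subset is contained in $V(I_0)$ and agrees with it over $\mathcal U$. Let $Z$ be its intersection with the $|\Sigma|$ equations $t(\tau_v)=2$. By Step 2, $Z$ is closed in $\Spec\bar R$ and contains the irreducible locus. It is cut out of $\Spec A'$ by $n+|\Sigma|$ equations, so Grothendieck's theorem finishes the proof.
\end{proof}

\section{Completed homology and classicality}\label{sec3}

We keep the notation of \ref{setup}. From now on $d$ is even and $p$ splits completely in $F$.

\subsection{Quaternionic forms}

\begin{para}\label{forms}
Let $D$ be the quaternion algebra over $F$ ramified exactly at the infinite places. Put $\psi=\chi\varepsilon$, $\bG_v=\GL_2(F_v)$ and $\bG=\prod_{v|p}\bG_v$. Let $Q$ be a finite set of places outside $S$. For each $v\in Q$ fix a quotient $\Delta_v$ of $k(v)^\times$ of $p$-power order, and put $\Delta_Q=\prod\Delta_v$. We map the Iwahori subgroup $\mathrm{Iw}_v$ to $k(v)^\times$ by the ratio of the diagonal entries. Consider the locally constant functions
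\[D^\times\backslash(D\otimes\A_F^\infty)^\times\to E/\cO\]
with central character $\psi$ which
\begin{itemize}
\item are invariant under $\GL_2(O_{F_v})$ for $v\notin S\cup Q$;
\item are invariant under $\ker(\mathrm{Iw}_v\to\Delta_v)$ for $v\in Q$;
\item transform under $\mathrm{Iw}_v$, for $v\in\Sigma$, by the character $k(v)^\times\to\mu_p$ whose value on the image of $\tau_v$ is $\zeta$.
\end{itemize}
Localize this space at the maximal ideal given by $T_w\equiv\tr\bar\rho(\Frob_w)$, $w\notin S\cup Q$. Let $M^\zeta_Q$ be the Pontryagin dual of the result. We omit $Q$ when it is empty, and we write $M$ for any one of these modules. The Banach space $\Pi=\Hom^{\mathrm{cont}}_\cO(M,E)$ is the corresponding space of continuous $E$-valued functions. Its locally algebraic vectors are spanned by automorphic representations of $D^\times$, and its smooth vectors are the forms of weight two \cite[\S1]{Ta06}. Such a representation either transfers to a regular algebraic cuspidal representation of $\GL_2$, or is a character $\eta\circ\mathrm{Nrd}$, with Galois representation $\eta\oplus\eta\varepsilon^{-1}$.

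Let $H\subset\prod_{v|p}\SL_2(O_{F_v})$ be the kernel of reduction modulo $p$. The group $\Delta_Q\times H$ acts with finitely many orbits on the underlying double coset space, taken modulo the centre. It acts freely, because the stabilizers come from finite subgroups of $D^\times/F^\times$ which embed in the torsion-free group $H$. Hence $M^\zeta_Q$ is finite free over $\cO[\Delta_Q][[H]]$, and $M_Q^\zeta/\varpi$ does not depend on $\zeta$.

If $\theta\equiv1\bmod\varpi$ is a character unramified outside $p$, then multiplication by $\theta\circ\mathrm{Nrd}$ replaces $\chi$ by $\chi\theta^2$. As $p$ is odd, all choices of $\chi$ are related in this way. So in proofs we may twist to make the order of $\psi$ finite and prime to $p$. Then every function above is the reduction of a form of weight two, and identities between Hecke operators can be checked on such forms. In this way, local-global compatibility away from $p$ gives an action on $M_Q^\zeta$ of $R_Q^\zeta$, the analogue of $R^\zeta$ for $G_{F,S\cup Q}$. Here $t(\Frob_w)$ acts as $T_w$, and
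\begin{equation}\label{diamond}
t(\sigma)=\delta+\delta^{-1}\quad\text{on }M^\zeta_Q
\end{equation}
if $\sigma$ is an element of inertia at $v\in Q$ with image $\delta\in\Delta_v$.
\end{para}

\begin{lem}\label{old}
For $v\in Q$ put $\vartheta_v=(q_v+1)^2\chi(\Frob_v)-q_vt(\Frob_v)^2$. There is an $R^\zeta_Q[\bG]$-linear map $(M^\zeta_Q)_{\Delta_Q}\to(M^\zeta)^{\oplus2^{|Q|}}$ whose kernel and cokernel are killed by a power of $\prod_{v\in Q}\vartheta_v$.
\end{lem}

\begin{proof}
The source is dual to the forms of Iwahori level at $Q$. We change the level at one place $v$ at a time. Let $j(f_1,f_2)=f_1+\diag(1,\varpi_v)f_2$ be the map from pairs of spherical forms to Iwahori forms. Composing $j$ with the two trace maps gives the matrix
\[\begin{pmatrix}q_v+1&T_v\\T_v&(q_v+1)\psi(\varpi_v)\end{pmatrix},\]
whose determinant is $\vartheta_v/q_v$. So there is an equivariant map $j'$ with $j'j=\vartheta_v$. A form of weight two and Iwahori level is, after inverting $p$, the sum of an element of the image of $j$ and of forms which are Steinberg at $v$. The latter are killed by $\vartheta_v$. Hence $\vartheta_v(jj'-\vartheta_v)=0$.
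\end{proof}

\subsection{The local theory}\label{local}

\begin{para}
Fix $v|p$. Let $R_v$ be the universal deformation ring of the pseudo-character $\tr\bar\rho|_{G_{F_v}}$ with determinant $\chi$. All representations of $\bG_v$ have central character $\psi$, and Banach representations are unitary. For a finite-dimensional continuous $E$-representation $U$ of $G_{F_v}^{\mathrm{ab}}$, let $I(U)$ be its continuous induction from the lower triangular Borel subgroup. Here $\diag(a,1)$ acts on $U$ by class field theory and the centre acts by $\psi$. We use the following results. Galois representations are twisted by $\varepsilon^{-1}$ relative to \cite{Pas13,PT}.

\begin{enumerate}
\item[(L1)] Let $\kC_v$ be the block attached to $\bar\rho|_{G_{F_v}}$ in the category dual to locally admissible smooth $\cO[\bG_v]$-modules. It is a direct factor with finitely many irreducible objects and a projective generator $P_v$. The functor $\mm_v=\Hom(P_v,-)$ is an equivalence from $\kC_v$ to compact right modules over $\cE_v=\End(P_v)$. The ring $R_v$ maps to the centre of $\cE_v$, and $\cE_v$ is finite over $R_v$ \cite[Theorems 1.2 and 1.3]{PT}. Applying $\mm_v$ to the dual of a unit ball and then taking the $E$-dual gives an equivalence $\bD$ from admissible Banach representations of finite length in the block to finite-dimensional left $\cE_v[1/p]$-modules \cite[\S4]{Pas13}.

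\item[(L2)] Let $r$ be an irreducible representation of $G_{F_v}$ whose trace is an $E$-point of $R_v$. There is a unique irreducible admissible Banach representation on which $R_v$ acts through $\tr r$ \cite[\S6]{PT}. If $r$ is de Rham with distinct weights, it has non-zero locally algebraic vectors \cite{Col}, \cite[Theorem 1.3]{CDP}.

\item[(L3)] Let $r$ be a crystalline representation with distinct weights whose trace is an $E$-point of $R_v$. Suppose that the smooth part of the locally algebraic representation attached to $r$ is an irreducible principal series. Then the universal unitary completion of this locally algebraic representation is admissible and lies in the block, and $R_v$ acts on it through $\tr r$. See \cite{BB,Pas09} for irreducible $r$ and \cite[Proposition 2.2.1]{BE} for reducible $r$.

\item[(L4)] Suppose that $\bar\rho|_{G_{F_v}}$ is reducible. Let $e_v\in\cE_v$ be the idempotent belonging to the infinite-dimensional irreducible objects. There is a surjection $\cO[[G_{F_v}]]\to e_v\cE_ve_v$ under which $g+\chi(g)g^{-1}$ maps to $t(g)e_v$, and $\bV=e_v\bD$ is Colmez's functor \cite[Theorems 1.2 and 1.4, \S1.1]{PT}. The irreducible Banach representations killed by $\bV$ are the characters, and $\bV(I(U))=U$ \cite{Col}. (The case of general $U$ follows from that of characters by specializing the universal character.) In particular, $R_v$ acts on $I(\delta)$ through $\delta+\chi\delta^{-1}$.

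\item[(L5)] In an irreducible smooth $\F$-representation of $\bG_v$, the vectors fixed by $1+p^nM_2(\Z_p)$ form a space of dimension $O(p^n)$ \cite{Mor}.
\end{enumerate}

We also recall that $I(\delta)$ is either irreducible or a non-split extension of an infinite-dimensional irreducible representation by a character. If $\delta$ and $\chi\delta^{-1}$ are de Rham and $\delta$ has the smaller weight, then the inducing character is locally algebraic and dominant. In that case the infinite-dimensional constituent has non-zero locally algebraic vectors.
\end{para}

\begin{para}
Let $\kC$ be the category of duals of smooth $\cO[\bG]$-modules which lie in $\kC_v$ for every $v|p$. For $N\in\kC$, the module $\mm_v(N)$ is closed in a product of copies of $N$, so it still lies in $\kC_w$ for $w\ne v$. The inverse functor $-\widehat\otimes_{\cE_v}P_v$ also preserves this condition, since it produces a quotient of such a product. So we can apply (L1) one place at a time; compare \cite[Appendix B]{GN}. We obtain an equivalence $\mm(-)$ from $\kC$ to compact right modules over $\cE=\widehat\bigotimes_v\cE_v$. It takes $\widehat\bigotimes N_v$ to $\widehat\bigotimes\mm_v(N_v)$.
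\end{para}

\subsection{Local-global compatibility}

The proof of the next result is Emerton's density argument \cite{Eme}, as adapted in \cite{Pan,Pas22}.

\begin{prop}\label{lgc}
The module $M^\zeta_Q$ lies in $\kC$. For $v|p$, the action of $R_v$ on it given by \textup{(L1)} agrees with the action through $R_v\to R^\zeta_Q$. The module $\mm_Q^\zeta=\mm(M^\zeta_Q)$ is finite over $R^\zeta_Q$ and flat over $\cO[\Delta_Q]$.
\end{prop}

\begin{proof}
Fix $v|p$. Start with $\psi$ of order prime to $p$ and multiply it by a power of the pro-$p$ part of $\varepsilon$. In this way we may assume that, for some $n\ge0$, we have $\psi(a)=a^n$ on $O_{F_v}^\times$ and on an open subgroup of each $O_{F_w}^\times$, $w|p$.

Let $K=\prod_{w|p}\GL_2(O_{F_w})$, and let $C_\psi(K)$ be the space of continuous functions on $K$ with central character $\psi$. Consider the locally algebraic functions in $C_\psi(K)$ which are algebraic at $v$. They have no common zero. They form a module over the algebra of such functions on $\prod_w\PGL_2(O_{F_w})$, and this algebra separates points. So they are dense, by the $p$-adic Stone--Weierstrass theorem. As a representation of $K$, the space $\Pi$ is a direct summand of a finite sum of copies of $C_\psi(K)$. Hence the automorphic representations $\pi$ with $\pi_v$ unramified span a dense subspace of $\Pi$.

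The dual of $M$ is locally admissible for $\bG_v$. So the projector onto $\kC_v$ and the action of $R_v$ in (L1) give continuous operators on $\Pi$. They commute with continuous $\bG_v$-maps from admissible Banach representations. If $\pi$ is infinite-dimensional, its contribution to $\Pi$ lies in a sum of images of the completion in (L3), for $r=\rho_\pi|_{G_{F_v}}$. If $\pi=\eta\circ\mathrm{Nrd}$, then $\bG_v$ acts by the subrepresentation $\eta\circ\det$ of $I(\eta)$. In both cases the projector is the identity and $R_v$ acts through $\tr\rho_\pi$. The first two assertions follow by density.

Since $M$ is finite over $\cO[[H]]$, its cosocle has finite length. So $\mm(M)$ is finite over $\cE$, hence over $\widehat\bigotimes R_v$, hence over $R_Q^\zeta$. Finally, $M$ is flat over $\cO[\Delta_Q]$, and the exact functor $\mm(-)$ commutes with tensoring by finite $\cO[\Delta_Q]$-modules.
\end{proof}

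\subsection{The dimension of the support}

\begin{prop}\label{dim}
Every irreducible component of $\Supp\mm^\zeta$ has dimension at least $2d+1$.
\end{prop}

\begin{proof}
Put $H_n=H^{p^n}$. Suppose that $N\in\kC_v$ is killed by $\varpi$. Its length is at most $\dim\mm_v(N)$. By (L5), its coinvariants under the $v$-factor of $H_n$ have dimension at most a constant times $p^n\dim\mm_v(N)$. The functor $\mm_v$ commutes with coinvariants at the other places. Treating the places in turn, we find a constant $C$ such that
\begin{equation}\label{growth}
\dim_\F N_{H_n}\le Cp^{dn}\dim_\F\mm(N)\qquad\text{for all $N\in\kC$ killed by $\varpi$.}
\end{equation}

Let $J$ be the maximal ideal of $\F[[H]]$. As $H$ is uniform, $\gr_J\F[[H]]$ is a polynomial ring in $3d$ variables \cite[Theorem 7.24]{DDMS}. The kernel of $\F[[H]]\to\F[H/H_n]$ lies between $J^{3dp^n}$ and $J^{p^n}$.

Let $\ka$ be a minimal prime of $\Supp\mm^\zeta$. Then $\mm(M[\ka])=\mm^\zeta[\ka]\neq0$, and $\varpi\notin\ka$ by flatness. Since $M/M[\ka]$ is $\varpi$-torsion free, $N=M[\ka]/\varpi$ is a non-zero submodule of the free $\F[[H]]$-module $M/\varpi$. Take an element of $N$ of $J$-adic order $i$ in $M/\varpi$. As $\gr_J\F[[H]]$ is a domain, its multiples show that
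\[\dim N_{H_n}\ge\dim N/J^{p^n}N\ge\dim\F[[H]]/J^{p^n-i}\gg p^{3dn}.\]

On the other hand, $N/JN$ is finite, so $\km^lN\subset JN$ for some $l$, where $\km$ is the maximal ideal of $R^\zeta$. Hence $\km^{3dlp^n}$ kills $N_{H_n}$. Apply \eqref{growth} to $N/\km^{3dlp^n}N$. As $\mm(N)$ is finite over $R^\zeta/(\ka,\varpi)$, we get $\dim N_{H_n}\ll p^{(d+e)n}$, where $e=\dim R^\zeta/(\ka,\varpi)$. Thus $e\ge2d$.
\end{proof}

\subsection{Classicality}

In this subsection $\zeta=1$ and $Q$ is empty. We write $R=R^1$, $\mm=\mm^1$ and $\mm^*=\Hom^{\mathrm{cont}}_\cO(\mm,E)$. For Banach representations $\Pi_v$ of finite length in the blocks, the equivalence $\mm(-)$ gives a natural $R$-linear isomorphism
\begin{equation}\label{adj}
\Hom_\cE\Bigl(\bigotimes_v\bD(\Pi_v),\mm^*\Bigr)\cong\Hom_{\bG}\Bigl(\widehat{\bigotimes_v}\,\Pi_v,\Pi\Bigr).
\end{equation}

\begin{prop}\label{classical}
Let $\kp\in\Supp\mm$ have residue field $E$. Assume that $\rho(\kp)$ is irreducible, and de Rham with distinct Hodge--Tate weights at every $v|p$. Then $\rho(\kp)\cong\rho_\pi$ for a regular algebraic cuspidal $\pi$.
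\end{prop}

The two lemmas below are needed only at places where $\rho(\kp)$ is reducible. At such a place two principal series have the right $R_v$-character, and we must find the one with locally algebraic vectors.

\begin{lem}\label{ord}
Let $v|p$. Let $U$ be a finite-dimensional representation $\sigma\mapsto[\sigma]$ of $G^{\mathrm{ab}}_{F_v}$ with a commuting action of $R$. For $\sigma,\tau\in G_{F_v}$ and $g\in G_F$, put $[\tau]^*=\chi(\tau)[\tau]^{-1}$ and
\[\lambda=t(\sigma\tau g)-[\sigma]t(\tau g)-[\tau]^*t(\sigma g)+[\sigma][\tau]^*t(g)\in\End(U).\]
Then $f\circ I(\lambda)=0$ for every continuous $R[\bG_v]$-linear map $f:I(U)\to\Pi$.
\end{lem}

\begin{proof}
Twist so that $\psi$ has order prime to $p$. Let $N_0$ be the upper unipotent subgroup of $\GL_2(O_{F_v})$. For $u\in U$, let $\varphi_u\in I(U)$ be the function equal to $u$ on $N_0$ and zero outside the translates of $N_0$ by the lower Borel subgroup. These functions topologically generate $I(U)$. They are fixed by $N_0$. For $0\neq a\in O_{F_v}$, the Hecke operator $[a]=[N_0\diag(a,1)N_0]$ sends $\varphi_u$ to $\varphi_{[a]u}$.

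Let $u$ run through a stable lattice in $U$, and scale $f$ to be integral. Modulo any power of $\varpi$, the $f(\varphi_u)$ form a finite module on which $[p]$ is bijective. So they are reductions of forms of weight two which are ordinary at $v$. It suffices to show that the Hecke operator $\lambda$ kills such forms. They are spanned by eigenforms. For an eigenform, local-global compatibility at $v$ gives a line of slope zero in the filtered module, and this line is weakly admissible. So $\rho_\pi|_{G_{F_v}}$ has a stable line with character $[\,\cdot\,]$. Hence $(\rho_\pi(\sigma)-[\sigma])(\rho_\pi(\tau)-[\tau]^*)=0$. Now multiply by $\rho_\pi(g)$ and take the trace.
\end{proof}

\begin{lem}\label{generic}
If $\ka$ is a minimal prime of $\Supp\mm$ and $v|p$, then $\rho(\ka)|_{G_{F_v}}$ is irreducible.
\end{lem}

\begin{proof}
We use the density of supercuspidal points, as in \cite{EP}. Twist so that $\psi$ has order prime to $p$, and choose $\mu\in M[\ka]\setminus\varpi M$. If the lemma fails, then $\mu$ vanishes on every eigenform whose Galois representation is irreducible at $v$. In particular it vanishes on all forms which are supercuspidal at $v$.

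Choose $\alpha\in M_2(\F_p)$ of trace zero with irreducible characteristic polynomial. For $n\ge1$, let $\theta_n$ be the character $1+p^nX\mapsto\zeta_p^{\tr(\alpha X)}$ of $1+p^nM_2(O_{F_v})$. An irreducible smooth representation containing $\theta_n$ contains a simple stratum, so it is supercuspidal \cite[\S\S13.3, 14.5]{BH}. But $\theta_n\equiv1\bmod\varpi$. So, by the freeness in \ref{forms}, every $\F$-valued form of principal level $p^n$ lifts to an $\cO$-valued form transforming by $\theta_n$. Hence $\mu\in\varpi M$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{classical}]
The spaces $\mm^*[\kp^n]$ are finite-dimensional, and non-zero by Nakayama's lemma. After enlarging $E$, every simple $\cE[1/p]$-submodule of $\mm^*[\kp]$ has the form $\bigotimes\bD(\Pi_v)$ with $\Pi_v$ irreducible. It suffices to find one in which every $\Pi_v$ has non-zero locally algebraic vectors. These vectors are then dense in $\Pi_v$, so \eqref{adj} gives a non-zero locally algebraic vector in $\Pi[\kp]$.

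By Proposition \ref{lgc} and (L2), the condition on $\Pi_v$ is automatic if $\rho(\kp)|_{G_{F_v}}$ is irreducible. Let $\Sigma_0$ be the set of the other places above $p$. We may assume that it is non-empty. For $v\in\Sigma_0$ there is a $G_{F_v}$-stable line whose character $\delta_v$ has the smaller weight, because a de Rham extension in the other order splits. We first note:
\begin{equation}\label{nochar}
\text{for $v\in\Sigma_0$, no non-zero $\cE_v$-submodule of $\mm^*[\kp^n]$ is killed by $e_v$.}
\end{equation}
Otherwise the largest such submodule, which is stable under $\cE$ and $R$, would contain some $\bigotimes\bD(\Pi_w)\subset\mm^*[\kp]$ with $\Pi_v$ a character. Then $\Pi[\kp]$ would contain a non-zero function fixed by $\SL_2(F_v)$. By strong approximation this function factors through the reduced norm. This contradicts the irreducibility of $\rho(\kp)$.

\emph{Step 1: a lattice over a curve.} By Lemma \ref{generic}, the support of $\mm_\kp$ contains a one-dimensional prime of $R_\kp$ at which $t|_{G_{F_v}}$ is irreducible for all $v\in\Sigma_0$. Normalize, complete and enlarge $E$. We get a map $R\to A=E[[s]]$ and a representation $\rho_A:G_F\to\GL_2(A)$ with trace $t$ lifting $\rho(\kp)$. The $\cE$-module $\tilde L=\Hom_R(\mm,A)$ is non-zero and finite free over $A$. Taking coefficients gives embeddings
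\[\tilde L/s^n\tilde L\hookrightarrow\Hom_R(\mm,A/s^n)\hookrightarrow\mm^*[\kp^n]^{\oplus n}\]
which are linear over $R$ and $\cE$. Put $e=\prod_{v\in\Sigma_0}e_v$ and $L=e\tilde L$. By \eqref{nochar}, $L\ne0$.

Fix $v\in\Sigma_0$. By (L4) and Proposition \ref{lgc}, the group $G_{F_v}$ acts on $L$, and $g+\chi(g)g^{-1}$ acts as $\tr\rho_A(g)$. Since $\rho_A[1/s]$ is irreducible on $G_{F_v}$, this action factors through the image $\mathcal A_v$ of $A[G_{F_v}]$ in $M_2(A)$ \cite{BLR}. Choose $\sigma_0\in G_{F_v}$ with distinct eigenvalues in $\rho(\kp)$. Diagonalize $\rho_A(\sigma_0)$ so that its first eigenvalue lifts $\delta_v(\sigma_0)$, and write $\rho_A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. Then $\mathcal A_v$ contains the matrix units $E_{11}$ and $E_{22}$, so
\[\mathcal A_v=\begin{pmatrix}A&s^iA\\s^jA&A\end{pmatrix}\]
for some $i,j\ge0$. The line with character $\delta_v$ is stable, so $j\ge1$. Put $L_1=E_{11}L$, $L_2=E_{22}L$, $\beta=s^iE_{12}$ and $\gamma=s^jE_{21}$. The maps $\beta:L_2\to L_1$ and $\gamma:L_1\to L_2$ compose in either order to $s^n$, where $n=i+j$.

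\emph{Step 2: $\gamma L_1\subset s^jL_2$.} Let $U=\gamma L_1/s^nL_2\subset L/s^nL$. It is killed by $E_{11}$, $\beta$ and $\gamma$. So $G_{F_v}$ acts on it through the character $d\bmod s^n$.

The representation $I(U)$ has no character as a quotient. Hence the natural map $\cE_ve_v\otimes_{e_v\cE_ve_v}U\to\bD(I(U))$ is surjective, and its kernel is killed by $e_v$. By \eqref{nochar}, the inclusion of $U$ therefore extends uniquely to an $\cE_v$-linear map $\bD(I(U))\to\mm^*[\kp^n]^{\oplus n}$. By uniqueness it is $R$-linear. For $w\neq v$ let $\cE_w'$ be the image of $\cE_w[1/p]$ in $\End(\mm^*[\kp^n])$. We obtain an $\cE$-linear map
\[\bD(I(U))\otimes\bigotimes_{w\ne v}\cE'_w\longrightarrow\mm^*[\kp^n]^{\oplus n}\]
which is injective on $U\otimes1$. By \eqref{adj} and Lemma \ref{ord}, every operator $\lambda$ of that lemma vanishes on $U$. For $\tau=\sigma_0$, this operator is multiplication by
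\[\tr\bigl((\rho_A(\sigma)-d(\sigma))(\rho_A(\sigma_0)-a(\sigma_0))\rho_A(g)\bigr)=(d(\sigma_0)-a(\sigma_0))\,b(\sigma)\,c(g).\]
The first factor is a unit. We can choose $\sigma\in G_{F_v}$ with $b(\sigma)$ of valuation $i$. As $\rho(\kp)$ is irreducible, we can choose $g\in G_F$ with $c(g)$ a unit. So $s^iU=0$. This says that $s^i\gamma L_1\subset s^{i+j}L_2$, as required.

\emph{Step 3: conclusion.} Since $j\ge1$, the subspace $L_1/sL_1$ of $L/sL$ is stable under $G_{F_v}$, which acts on it by $\delta_v$. Let $W$ be the intersection of these subspaces over $v\in\Sigma_0$. It is the reduction of the image in $L$ of the product of the commuting idempotents $E_{11}\in\mathcal A_v$. It is non-zero, because $L[1/s]$ is a non-zero module over the matrix algebra $\bigotimes_v\mathcal A_v[1/s]$.

By (L4), $W$ is stable under $e\cE e$, so $e\cE W=W$. Take a simple submodule $\bigotimes\bD(\Pi_v)$ of $\cE W\subset\mm^*[\kp]$. Its image under $e$ lies in $W$, and is non-zero by \eqref{nochar}. So $\bV(\Pi_v)=\delta_v$ for $v\in\Sigma_0$. A simple module not killed by $e_v$ is determined by its $e_v$-part. Hence $\Pi_v$ is the infinite-dimensional constituent of $I(\delta_v)$, which has non-zero locally algebraic vectors.
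\end{proof}

\section{Patching at a nice prime}\label{sec4}

\subsection{Statement and deformation rings}

\begin{thm}\label{patch}
If a nice prime $\kq$ lies in $\Supp\mm^1$, then so does every prime of $R^1$ contained in $\kq$.
\end{thm}

\begin{para}
After enlarging $E$, we may assume that the normalization of $\bar R/\kq$ is $\F[[T]]$. Put $k=\F((T))$, and choose a lattice $\rho_\kq:G_{F,S}\to\GL_2(\F[[T]])$ in $\rho(\kq)$. We deform $\rho_\kq$ over $k$, using coefficient rings as in \cite[\S3.5]{BIP}.

Let $A$ be a complete Noetherian local $\cO$-algebra with a local map to $\F[[T]]$. Write $A^\sharp$ for the completed local ring of $A[[T]]$ at the kernel of $A[[T]]\to\F[[T]]$. It is flat over $A$ and has residue field $k$. If $A$ is a domain, then $\dim A^\sharp=\dim A$. The ring $\Lambda=\cO^\sharp$ is a discrete valuation ring with uniformizer $\varpi$.

An Artinian local $\Lambda$-algebra $C$ with residue field $k$ is finite over some $(\cO/\varpi^n)((T))$, which gives it a topology. A compact subset of $C$ which reduces into $\F[[T]]$ generates a finite local $\cO[[T]]$-subalgebra with residue field $\F$. Consequently $(R^{\ps})^\sharp$ represents the continuous pseudo-deformations of $\tr\rho_\kq$ to such rings $C$. As $\rho_\kq$ is irreducible over $k$, these are the same as its deformations \cite[Theorem 2.22]{Che}. The same holds with auxiliary ramification, and likewise for local lifting rings. All determinants are fixed to be $\chi$.
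\end{para}

\begin{para}\label{localrings}
For $v|p$, let $R_v^\square$ be the universal lifting ring of $(\rho_\kq\bmod T)|_{G_{F_v}}$. It is flat over $\cO$ of relative dimension $6$, and $R_v^\square/\varpi$ is normal \cite[\S5]{BIP}. Put $R_p^\square=\widehat\bigotimes_{v|p}R_v^\square$. As $\F$ is perfect, $R^\square_p/\varpi$ is normal, and hence so is $R_p^\square$. The ring $(R_p^\square)^\sharp$ has dimension $6d+1$ and classifies tuples of lifts of the $\rho_\kq|_{G_{F_v}}$.

For $v\in\Sigma$, every lift of $\rho_\kq|_{G_{F_v}}$ has pro-$p$ image, so it is determined by the images of $\phi_v$ and $\tau_v$. After an unramified twist we may take these in $\SL_2$. Define $\cO$-schemes
\[X_v^\zeta=\{(\Phi,\Theta)\in\SL_2\times\SL_2:\Phi\Theta\Phi^{-1}=\Theta^{q_v},\ \tr\Theta=\zeta+\zeta^{-1}\},\qquad X^\zeta=\prod_{v\in\Sigma}X_v^\zeta.\]
Their special fibres do not depend on $\zeta$. The representation $\rho_\kq$ gives a point $x\in X^\zeta(k)$. All its matrices are unipotent, because $\kq$ is nice. The completed local ring of $X^\zeta_\Lambda$ at $x$ classifies tuples of lifts at $\Sigma$ in which each $\tau_v$ has trace $\zeta+\zeta^{-1}$.
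\end{para}

The next lemma is the geometry behind Taylor's Ihara avoidance \cite{Ta08}. We prove it by adding a stable line, in the manner of \cite{KisFF}.

\begin{lem}\label{geometry}
Let $C$ be a complete Noetherian normal local domain, flat over $\cO$, whose residue field contains $k$. Let $B^\zeta$ be the completed local ring of $X^\zeta_C$ at $x$, and put $n=\dim C+3|\Sigma|$. Then $\dim B^\zeta\le n$. Moreover:
\begin{enumerate}
\item If $\zeta\ne1$, then $\Spec B^\zeta$ is irreducible.
\item $\Spec B^1$ is a finite union of irreducible closed sets, each of which contains a prime of dimension $n-1$ which contains $\varpi$ and lies in none of the others.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde X_v^\zeta\subset X_v^\zeta\times\mathbb P^1$ classify lines stable under $\Phi$ on which $\Theta$ acts by $\zeta$. It is proper over $X^\zeta_v$. It is also surjective: if $\Theta$ is not scalar, then $\Phi$ preserves its $\zeta$-eigenline, and otherwise any eigenline of $\Phi$ will do. Its fibre over $x$ is, as a set, a point or $\mathbb P^1$. Locally on $\mathbb P^1$ we can write $\Phi=\left(\begin{smallmatrix}\alpha&y\\0&\alpha^{-1}\end{smallmatrix}\right)$ and $\Theta=\left(\begin{smallmatrix}\zeta&z\\0&\zeta^{-1}\end{smallmatrix}\right)$. If $\zeta\neq1$, then $\Theta^p=1$, so $\Theta^{q_v}=\Theta$. The only equation is therefore
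\[(\alpha-\alpha^{-1})z=(\zeta-\zeta^{-1})y\quad\text{if }\zeta\ne1,\qquad(\alpha^2-q_v)z=0\quad\text{if }\zeta=1.\]
The fibres over $\Spec\cO$ have dimension $3$, so $\dim B^\zeta\le n$.

(1) The scheme $\prod_v\tilde X_v^\zeta$ is flat and Cohen--Macaulay over $\cO$, with smooth generic fibre and geometrically reduced special fibre. Its base change to $C$ is normal, by Serre's criterion. By excellence, so is its pullback to $\Spec B^\zeta$. This pullback is proper over a local scheme and has connected closed fibre. So it is connected, hence irreducible. It surjects onto $\Spec B^\zeta$.

(2) Each $\tilde X_v^1$ is the union of the two smooth $\cO$-schemes $\{z=0\}$ and $\{\alpha^2=q_v\}$. Choose one of them for every $v\in\Sigma$. As in (1), the pullback of their product to $\Spec B^1$ is empty or irreducible. The non-empty images are closed and cover $\Spec B^1$. In the special fibre of $X_v^1$, the two pieces have images $\{\Theta=1\}$ and $\{\tr\Phi=\pm2\}$. These have pure dimension $3$ and meet in dimension $2$. So each of our closed sets has special fibre of dimension $n-1$, and two different special fibres meet in dimension at most $n-2$.
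\end{proof}

\subsection{Taylor--Wiles primes}

Write $\ad^0$ for $\ad^0\rho_\kq$ over $k$, and put $r=\dim_kH^1(G_{F,S},\ad^0(1))$. No open subgroup of $G_{F,S}$ has non-zero invariants in $\ad^0$.

\begin{lem}\label{TW}
For each $N\ge1$ there is a set $Q_N$ of $r$ places outside $S$ such that
\begin{itemize}
\item $q_v\equiv1\bmod p^N$ and $\rho_\kq(\Frob_v)$ has distinct eigenvalues, for every $v\in Q_N$;
\item no non-zero class in $H^1(G_{F,S},\ad^0(1))$ is trivial at all $v\in Q_N$.
\end{itemize}
\end{lem}

\begin{proof}
It suffices to find, for each cocycle $\kappa$ with non-zero class, infinitely many places $v$ as in the first condition at which $\kappa$ is non-trivial. Let $\Gamma\subset G_{F,S}$ be the subgroup fixing $\zeta_{p^N}$. By inflation-restriction, $\kappa|_\Gamma$ is not a coboundary. So $\rho'=(1+\epsilon\kappa)\rho_\kq$ is a non-trivial deformation of the irreducible representation $\rho_\kq|_\Gamma$ to $k[\epsilon]/\epsilon^2$. Deformations are determined by their traces, so $f(\sigma)=\tr(\kappa(\sigma)\rho_\kq(\sigma))$ is not identically zero on $\Gamma$.

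Let $\mathcal G$ be the Zariski closure of $\rho'(\Gamma)$ in $\GL_2(\bar k[\epsilon])$, viewed as an algebraic group over $\bar k$. Then $f$ is a regular function on $\mathcal G$, and it is non-zero on some component. Each component maps onto a coset of $\SL_2$ in $\GL_2$, on which the discriminant of the characteristic polynomial is not identically zero. So there is $\sigma\in\Gamma$ such that $f(\sigma)\ne0$ and $\rho_\kq(\sigma)$ has distinct eigenvalues. These conditions are open, so by Chebotarev's theorem they hold for infinitely many Frobenius elements. Finally, $f(\sigma)\ne0$ implies $\kappa(\sigma)\notin(\sigma-1)\ad^0$.
\end{proof}

\begin{para}\label{presentation}
Put $Q_0=\emptyset$. Let $R_N^\square$ classify deformations of $\rho_\kq$ over $k$, unramified outside $S\cup Q_N$, with a framing at each place of $S$. It is a power series ring in $4|S|-1$ variables over the unframed ring, and it surjects onto $R_0^\square$. Its tangent space relative to the local lifting rings at $S$ has dimension
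\[\dim H^1_S+\sum_{v\in S}\dim H^0(G_{F_v},\ad^0)+|S|-1,\]
where $H^1_S\subset H^1(G_{F,S\cup Q_N},\ad^0)$ consists of the classes trivial at $S$; compare \cite[\S3.2]{KisFF}. The Greenberg--Wiles formula holds over $k$, by passage to the limit from finite coefficients. For $N\ge1$ the dual Selmer group vanishes by Lemma \ref{TW}. Each place of $Q_N$ contributes $1$ to the formula, each infinite place $-1$, and each $v\in S$ contributes $-\dim H^0(G_{F_v},\ad^0)$. So the dimension above is
\[g=r+|S|-1-d.\]

Put $C=(R_p^\square)^\sharp[[x_1,\dots,x_g]]$, and let $B^\zeta$ be the completed local ring of $X_C^\zeta$ at $x$. The integer $n$ of Lemma \ref{geometry} is then
\[n=6d+1+g+3|\Sigma|=2d+4|S|+r.\]
Let $R_N^{\square,\zeta}$ be the quotient of $R_N^\square$ by the equations $t(\tau_v)=\zeta+\zeta^{-1}$. Fix a minimal set of generators of $R_0^\square$ over the local lifting rings. Lift it to $R_N^\square$, and complete it to a set of $g$ generators by elements of $\ker(R_N^\square\to R_0^\square)$. This gives surjections $B^\zeta\to R_N^{\square,\zeta}$. Modulo $\varpi$ they do not depend on $\zeta$. The composite $B^\zeta\to R_0^{\square,\zeta}$ does not depend on $N$; let $\kb$ be its kernel.
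\end{para}

\subsection{The patched module}

\begin{para}
Fix $\zeta$ and drop it from the notation. For $v\in Q_N$ take $\Delta_v$ of order $p^N$. Let $\mathcal S=\cO[s_1,\dots,s_r]$ map onto $\cO[\Delta_{Q_N}]$ by sending the $1+s_i$ to generators of the groups $\Delta_v$. Put $\kn=(\varpi,s_1,\dots,s_r)$ and
\[\cM_N=\mm_{Q_N}^\zeta\otimes_{R_{Q_N}^\zeta}R_N^{\square,\zeta}.\]
This is a finite $B$-module with a commuting action of $\mathcal S$. For $N\ge1$ we have the following.
\begin{enumerate}
\item[(a)] $\cM_N$ is flat over $\cO[\Delta_{Q_N}]$, and $\cM_N/(s_1,\dots,s_r)\cong\cM_0^{\oplus2^r}$. This follows from Proposition \ref{lgc} and Lemma \ref{old}. Indeed, $-\vartheta_v$ reduces in $k$ to the discriminant of $\rho_\kq(\Frob_v)$, so it is a unit in $R_N^{\square,\zeta}$.
\item[(b)] $s_i^2\cM_N\subset\kb\cM_N$. Indeed, \eqref{diamond} gives $(\delta-1)^2=\delta(t(\sigma)-2)$.
\item[(c)] $\overline\cM=(\cM_0/\varpi)^{\oplus2^r}$ has dimension at least $2d+4|S|-1=n-r-1$. This follows from Proposition \ref{dim}, since $\kq$ lies in the support of $\mm^\zeta/\varpi=\mm^1/\varpi$.
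\end{enumerate}
By (a) and (b), the number of generators of $\cM_N$ over $B$ is bounded independently of $N$.

We patch with a non-principal ultrafilter on the positive integers, following \cite{Sch}. As in \cite{OAI}, this replaces $k$ by its ultrapower $k^*$. Let $B^*$ be the ultrapower of $B$. Let $\cM^*$ be the ultraproduct of the $\cM_N$, which is a finite $B^*$-module. Put
\[B_\infty=\varprojlim_jB^*/\km_B^jB^*,\qquad\cM_\infty=\cM^*\otimes_{B^*}B_\infty.\]
The ring $B_\infty$ is complete, local and Noetherian, with maximal ideal $\km_BB_\infty$ and residue field $k^*$. The ring $B^*$ is flat over $B$, since products of flat modules over a Noetherian ring are flat. Hence $B_\infty$ is faithfully flat over $B$.

Define $C_\infty$ from $C$ in the same way. Then $B_\infty$ is the completed local ring of $X^\zeta_{C_\infty}$ at $x$. The ring $C$ is normal, by \ref{localrings} and excellence. The map $C\to C_\infty$ is flat, and its closed fibre is the separable field extension $k^*/k$. So it is formally smooth, and hence regular by Andr\'e's theorem \cite{And}. Thus $C_\infty$ is normal, of the same dimension as $C$, and Lemma \ref{geometry} applies to $B_\infty$.
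\end{para}

\begin{lem}\label{patched}
The element $\varpi$ is a non-zero-divisor on $\cM_\infty$, and $\dim\cM_\infty\ge n$.
\end{lem}

\begin{proof}
Fix $j$. For large $N$, the module $\cM_N/\kn^{j+1}$ is flat over $\mathcal S/\kn^{j+1}$ by (a). So there are exact sequences
\[0\to\kn^j/\kn^{j+1}\otimes_\F(\overline\cM\otimes_BB^*)\to\cM^*/\kn^{j+1}\to\cM^*/\kn^j\to0.\]
By flatness, $\mathrm{Tor}_1^{B^*}(\overline\cM\otimes_BB^*,B_\infty)=\mathrm{Tor}_1^B(\overline\cM,B_\infty)=0$. By induction on $j$, $\mathrm{Tor}_1^{B^*}(\cM^*/\kn^j,B_\infty)=0$ too, so the sequences stay exact after tensoring with $B_\infty$. Hence
\[\gr_\kn\cM_\infty=\gr_\kn\mathcal S\otimes_\F(\overline\cM\otimes_BB_\infty).\]
That is, $\varpi,s_1,\dots,s_r$ is a quasi-regular sequence on $\cM_\infty$. The $s_i$ generate a finite commutative $B_\infty$-algebra of endomorphisms of $\cM_\infty$, and by (b) they lie in its Jacobson radical. So the sequence is regular \cite[Theorem 16.3]{Mat}. By (c), $\dim\cM_\infty=r+1+\dim\overline\cM\ge n$.
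\end{proof}

\subsection{Proof of Theorem \ref{patch}}

Take $\zeta\neq1$. By Lemmas \ref{geometry}(1) and \ref{patched}, $\cM_\infty^\zeta$ has full support over $B_\infty^\zeta$. Modulo $\varpi$ nothing depends on $\zeta$. So $\Supp\cM_\infty^1$ contains the special fibre of $\Spec B^1_\infty$.

Let $Y$ be one of the closed sets of Lemma \ref{geometry}(2), and let $y\in Y$ be the prime given there. It lies in $\Supp\cM^1_\infty$. It is not minimal in the support, because $\varpi$ is a non-zero-divisor. So the support contains a prime $y'\subsetneq y$, of dimension at least $n$. This prime can only lie in $Y$, so it is the generic point of $Y$. Thus $\cM^1_\infty$ has full support.

By (b), the support of $\cM^1_\infty/\kb$ is contained in that of
\[\cM^1_\infty/(s_1,\dots,s_r)=(\cM^1_0)^{\oplus2^r}\otimes_{B^1}B^1_\infty.\]
By faithful flatness, $\cM_0^1=\mm^1\otimes_{R^1}R_0^{\square,1}$ has full support over $B^1/\kb=R_0^{\square,1}$. The map $R^1_\kq\to R_0^{\square,1}$ is also faithfully flat. So $\mm^1_\kq$ has full support over $R^1_\kq$. \qed

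\section{The main theorem}\label{sec5}

\subsection{Base change}\label{bc}

Let $\rho$ and $\pi_0$ be as in Theorem \ref{main}, and choose $E$ so that both are defined over it. The restriction of $\rho$ to a finite totally real Galois extension stays irreducible. Otherwise it would be a sum of two conjugate de Rham characters. A de Rham character of a totally real field has the same weight at all places above $p$, so the two weights would be equal. The same applies to $\rho_{\pi_0}$. By soluble base change and descent \cite[\S1]{BLGHT}, we may therefore replace $F$ by a soluble totally real extension in which $p$ splits completely, and we may do so repeatedly.

Let $\Sigma$ be the set of places prime to $p$ at which $\rho$ or $\pi_0$ is ramified. After each base change, we replace $\Sigma$ by the set of places above it. By prescribing local extensions \cite[Lemma 4.1.2]{CHT}, we arrange that for each $v\in\Sigma$:
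\begin{itemize}
\item $q_v\equiv1\bmod p$ and $\bar\rho|_{G_{F_v}}$ is trivial;
\item inertia at $v$ acts unipotently in $\rho$ and in $\rho_{\pi_0}$.
\end{itemize}
By weak approximation, there is a totally real quadratic extension which is split above $p$ and inert at $\Sigma$. It doubles $d=[F:\Q]$ and does not change $|\Sigma|$. Repeating this, we may assume that $d$ is even and
\begin{equation}\label{large}
2d-|\Sigma|-1>d+|\Sigma|.
\end{equation}
We are now in the situation of the previous sections, with $\chi=\det\rho$, and $\rho=\rho(\kp)$ for a prime $\kp$ of $R^1$. The Jacquet--Langlands transfer of $\pi_0$, twisted as in \ref{forms}, shows that $M^1\ne0$. So $\mm^1\ne0$.

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z$ be as in Proposition \ref{conn}. It contains all nice primes. We first show that $Z\subset\Supp\mm^1$.

By Proposition \ref{dim}, the special fibre of $\Supp\mm^1$ has dimension at least $2d$. By Lemma \ref{nice} it contains a nice prime. By Theorem \ref{patch}, at least one irreducible component of $Z$ lies in $\Supp\mm^1$. Let $Z_1$ be the union of all such components, and $Z_2$ the union of the others. If $Z_2$ were non-empty, then $Z_1\cap Z_2$ would contain a nice prime, by Proposition \ref{conn}, \eqref{large} and Lemma \ref{nice}. Theorem \ref{patch} would then put a component of $Z_2$ in $\Supp\mm^1$, which is absurd. So every nice prime lies in $\Supp\mm^1$.

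The completed local ring of $R^{\ps}$ at $\kp$ is the universal deformation ring of $\rho$ over $E$ with determinant $\chi$. By the Euler characteristic formula it has dimension at least $2d$. So $\kp$ lies on an irreducible component of $\Spec R^1$ of dimension at least $2d+1-|\Sigma|$. By \eqref{large} and Lemma \ref{nice}, the special fibre of this component contains a nice prime. By Theorem \ref{patch}, the whole component lies in $\Supp\mm^1$. In particular $\kp\in\Supp\mm^1$, and Proposition \ref{classical} shows that $\rho$ is automorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Suppose that $\bar\rho=\bar\chi_1\oplus\bar\chi_2$, and let $\bar\eta$ be an extension of $\bar\chi_1/\bar\chi_2$ to $G_\Q$. It is odd. By \cite[Theorem 2.1]{BM}, which is proved by a congruence with an Eisenstein series, $\bar\eta\oplus1$ arises from a cuspidal eigenform of weight at least two. Its base change to the abelian field $F$ is cuspidal, by the first paragraph of \ref{bc}. Twisting it by the Teichm\"uller lift of $\bar\chi_2$ gives $\pi_0$. If $F=\Q$ and $\bar\rho$ is irreducible, then $\pi_0$ exists by Serre's conjecture \cite{KW}.
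\end{proof}

\end{document}
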